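\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{note}[theo]{Remark}
\newtheorem{definition}[theo]{Definition}

\title{Hearing the nuclei of a crystal: the density of states determines the atomic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In mean-field models, the electrons of a crystal are governed by a periodic Schr\"odinger operator with a Coulomb singularity at each nucleus. In this paper, we prove that the integrated density of states of this operator determines the positions and the charges of all the nuclei, up to an isometry of $\R^3$. The lattice need not be known, no genericity is assumed, and the density of states is only needed modulo $\cO(\lambda^{-\infty})$ at high energy. If the band functions are known, the isometry is a translation, possibly composed with an inversion. In particular, crystals with the same diffraction pattern are distinguished by their electronic spectra unless they are congruent. The proof extracts from the spectrum the contributions of polygons with vertices at the nuclei, and isolates individual polygons by an arithmetic argument.
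\end{abstract}

\section*{Introduction}

The band structure and the density of states of a crystal are computed from a periodic Hamiltonian $-\Delta+V$, whose potential has a Coulomb singularity at each nucleus. The inverse problem asks whether these spectral data identify the crystal. Two lines of work bear on this question.

The first is the inverse spectral theory of periodic operators (see \cite{Kuchment} for a survey). In dimension one, potentials with the same bands form large families, and sums of one-dimensional potentials inherit this flexibility. Eskin, Ralston and Trubowitz \cite{ERT} showed that rigidity nevertheless appears in higher dimension, for generic analytic potentials on suitable lattices; see also \cite{GK}. In dimension three, Veliev \cite{Veliev} reconstructed a dense class of trigonometric polynomials from their band functions. These results use finer data than the density of states, and they concern smooth potentials which are generic or have a special form. The potential of a crystal is singular, and its nuclei usually occupy very symmetric positions.

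The second is the phase problem of crystallography. Diffraction intensities give the pair correlation of the atoms, and this does not determine the structure \cite{Patterson,Rosenblatt}. The correlations of all orders do determine it \cite{AK}. For arbitrary real charges, however, no fixed order is sufficient (see \cite{GM} and Section~\ref{sec:examples}).

This paper solves the inverse problem for the nuclei. We show that the density of states, a single function of one variable, determines their positions and charges for every crystal. To our knowledge, this was not known even with the full band structure as data.

The high-energy spectrum is expanded over paths which are scattered at the nuclei. This picture is classical in the theory of X-ray absorption \cite{RA}, and rigorous trace formulas of this kind are known for a point interaction \cite{Hillairet} and for conic manifolds \cite{FW}. We prove the version needed here directly from the Born series. The main difficulty lies elsewhere: the spectrum only gives the sum over all paths of a given length, and a symmetric crystal has many such paths. We use long, almost flat polygons whose side lengths are linearly independent over the field generated by the coordinates of the nuclei. Their total length determines their sides up to a common isometry, and the angular dependence of Coulomb scattering determines the order of the sides.

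Section~\ref{sec:setting} introduces the model and the spectral invariants. The results are stated in Section~\ref{sec:main}, illustrated in Section~\ref{sec:examples} and discussed in Section~\ref{sec:conclusion}. The proofs occupy Section~\ref{sec:proofs}, with two technical lemmas deferred to the appendix.

\section{The inverse problem}
\label{sec:setting}

\subsection{The periodic Hamiltonian}

Let $\Gamma\subset\R^3$ be a lattice with unit cell $\Omega$. A \emph{crystal} is a nonzero $\Gamma$-periodic function $Z:\R^3\to\R$ such that $X=\{Z\neq0\}$ is finite modulo $\Gamma$. The points $a\in X$ are the nuclei and the numbers $Z(a)$ are their charges, which may have either sign.

\begin{definition}
\label{def:admissible}
A real $\Gamma$-periodic function $V\in C^\infty(\R^3\setminus X)$ is an admissible potential for $Z$ if
\begin{equation}
\label{eq:admissible}
|\partial^\alpha V(x)|\le C_\alpha\dist(x,X)^{-1-|\alpha|}\quad\text{for all }\alpha,
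\qquad
\lim_{x\to a}|x-a|\,V(x)=-Z(a)\quad\text{for all }a\in X .
\end{equation}
\end{definition}

Examples are the periodic Coulomb potential of the nuclei in a neutralizing background and the screened potential $-\sum_a Z(a)e^{-\mu|x-a|}/|x-a|$. Any smooth real $\Gamma$-periodic function may be added to them.

For $k\in\R^3$, let $H(k)=-\Delta+V$ act on $L^2(\Omega)$ with the Bloch conditions $u(x+\gamma)=e^{ik\cdot\gamma}u(x)$, $\gamma\in\Gamma$. Since $V\in L^2(\Omega)$, this operator is self-adjoint and has a Hilbert--Schmidt resolvent. Its eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\dots$ are the band functions. The integrated density of states is
\[
N(\lambda)=\frac1{(2\pi)^3}\int_{\Omega^*}\#\{j:\lambda_j(k)\le\lambda\}\dd k ,
\]
where $\Omega^*$ is a cell of the dual lattice. We write $N_0$ for the free integrated density of states and $\langle V\rangle$ for the mean of $V$.

\subsection{The Born expansion}

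Let $z=\kappa^2$ with $\operatorname{Im}\kappa\ge\sigma\ge1$. The free resolvent $R_0=R_0(k,z)$ has the kernel
\[
\sum_{\gamma\in\Gamma}e^{ik\cdot\gamma}\frac{e^{i\kappa|x-y-\gamma|}}{4\pi|x-y-\gamma|}.
\]
It is dominated by the kernel for $k=0$ and $\kappa=i\sigma$. Applying Parseval's identity to the latter gives
\begin{equation}
\label{eq:HS}
\|WR_0\|_{\mathrm{HS}}\le C\sigma^{-1/2}\|W\|_{L^2(\Omega)}\qquad\text{for all }W\in L^2(\Omega).
\end{equation}
We fix $\sigma$ so large that the right-hand side is at most $1/2$ for $W=V$.

For $\gamma\in\Gamma$ and $n\ge2$, a \emph{configuration} is a sequence $x=(x_i)_{i\in\Z}$ in $\R^3$ with $x_{i+n}=x_i+\gamma$, taken modulo translation by $\Gamma$. Its length is $\ell(x)=\sum_{i=1}^n|x_{i+1}-x_i|$. We define signed measures $m_{\gamma,n}$ on $[0,\infty)$ by
\begin{equation}
\label{eq:m}
\int f\dd m_{\gamma,n}=\frac{(-1)^n}{n|\Omega|}\int_{\Omega\times\R^{3(n-1)}}f(\ell(x))\prod_{i=1}^n\frac{V(x_i)}{4\pi|x_{i+1}-x_i|}\dd x_1\cdots\mathrm dx_n ,
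\end{equation}
and we set $m_\gamma=\sum_{n\ge2}m_{\gamma,n}$. Writing traces as integrals of kernels, we obtain
\begin{equation}
\label{eq:B}
B(k,z):=\sum_{n\ge2}\frac{(-1)^n}{n}\tr(VR_0)^n=|\Omega|\sum_{\gamma\in\Gamma}e^{-ik\cdot\gamma}\int_0^\infty e^{i\kappa t}\dd m_\gamma(t).
\end{equation}
This identity holds order by order in $n$. All sums and integrals converge absolutely, by \eqref{eq:HS} with $W=|V|$, $k=0$ and $\kappa=i\sigma$.

\subsection{Polygons}

\begin{definition}
A polygon with $r$ vertices and displacement $\gamma\in\Gamma$ is a sequence $(a_i)_{i\in\Z}$ in $X$, taken modulo translation by $\Gamma$, such that for all $i$
\[
a_{i+r}=a_i+\gamma,\qquad a_{i+1}\ne a_i,\qquad u_i\neq u_{i-1},\qquad\text{where } u_i=\frac{a_{i+1}-a_i}{|a_{i+1}-a_i|}.
\]
Its sides are the vectors $a_{i+1}-a_i$, $1\le i\le r$, and its length is $\ell(a)$. It is closed if $\gamma=0$.
\end{definition}

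There are finitely many polygons with $r$ vertices, displacement $\gamma$ and length $L$. Summing over them, we set
\begin{equation}
\label{eq:S}
S_{\gamma,r}(L)=\frac1{r|\Omega|}\sum_{a}\ \prod_{i=1}^r\frac{Z(a_i)}{|a_{i+1}-a_i|\,|u_i-u_{i-1}|^2}.
\end{equation}
Up to normalization, $Z(a_i)/|u_i-u_{i-1}|^2$ is the Rutherford amplitude at $a_i$.

\section{Main results}
\label{sec:main}

Let $Z$ and $Z'$ be two crystals, with lattices $\Gamma$ and $\Gamma'$ and admissible potentials $V$ and $V'$. Objects attached to the second crystal carry a prime.

\begin{theo}
\label{theo:dos}
Assume that $N(\lambda)-N'(\lambda)=\cO(\lambda^{-M})$ as $\lambda\to+\infty$, for every $M$. Then there exist $A\in\mathrm O(3)$ and $a\in\R^3$ such that
\[
Z(x)=Z'(a+Ax)\qquad\text{for all }x\in\R^3 .
\]
\end{theo}

The function $N$ is invariant under isometries, so this ambiguity cannot be reduced. The band functions also fix the orientation of the crystal.

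\begin{theo}
\label{theo:bands}
Assume that $\Gamma=\Gamma'$ and that $\lambda_j(k)=\lambda_j'(k)$ for all $j$ and $k$. Then there exist $a\in\R^3$ and a sign such that $Z(x)=Z'(a\pm x)$ for all $x\in\R^3$.
\end{theo}

This is optimal too, because translations and the inversion preserve the bands of a real potential. When the potential is a function of the nuclei, the two theorems immediately determine it.

\begin{cor}
Suppose that $V$ and $V'$ are the periodic Coulomb potentials with mean zero of $Z$ and $Z'$. Alternatively, suppose that both are admissible sums of the form $\sum_{a\in X}v_{Z(a)}(|x-a|)$, for one family $(v_\zeta)$ of radial atomic potentials. Then the conclusions of Theorems~\ref{theo:dos} and~\ref{theo:bands} hold with $V,V'$ in place of $Z,Z'$.
\end{cor}

\begin{note}
The singularities are essential in Theorem~\ref{theo:dos}. For a smooth periodic potential, $N$ has a complete expansion in powers of $\lambda$, whose coefficients are averages of polynomials in $V$ and its derivatives \cite{PS}. If $V$ is a sum of smooth atomic potentials with disjoint supports, moving the atoms slightly therefore changes $N$ only by $\cO(\lambda^{-\infty})$.
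\end{note}

\section{Examples}
\label{sec:examples}

We take $\Gamma=\Z^3$ and place the nuclei of the unit cell on the first axis.

First put unit charges at the abscissas $\frac18\{0,1,3,4\}$ for one crystal and $\frac18\{0,1,2,5\}$ for the other. These sets have the same differences modulo $1$, so the crystals have the same diffraction intensities \cite{Patterson}. They are not congruent, since only the second has a nucleus with two neighbours at distance $1/8$. By Theorem~\ref{theo:dos}, their densities of states differ, whichever admissible potentials are chosen.

Next let $n\ge3$ and put the charge $2+\cos(2\pi j/n+\theta)$ at the abscissa $j/n$, with $0\le\theta\le\pi/n$. The Fourier coefficient of this charge distribution at $2\pi q$, $q\in\Z^3$, vanishes unless $q_1\equiv0,\pm1$ modulo $n$. In a product of fewer than $n$ such coefficients with total frequency zero, the phases $e^{\pm i\theta}$ cancel. Hence the correlations of order less than $n$ do not depend on $\theta$. The largest charge is $2+\cos\theta$, so these crystals are pairwise non-congruent and the density of states determines $\theta$. This example explains why the proof uses polygons with arbitrarily many vertices.

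\section{Concluding remarks}
\label{sec:conclusion}

The atomic structure of a crystal with point nuclei is a spectral invariant. Two questions are not answered here. First, for a general admissible potential we recover the nuclei, but not the regular part of $V$. Second, the argument uses arbitrarily high energies and very long polygons. It gives uniqueness, but no stability estimate for data on a bounded energy range.

\section{Proof of Theorems~\ref{theo:dos} and~\ref{theo:bands}}
\label{sec:proofs}

The proof goes from the spectrum to the measures $m_\gamma$, then to the sums over polygons, and finally to the correlations of the nuclei. Each step is the subject of one proposition.

\begin{prop}
\label{prop:invariance}
Under the assumption of Theorem~\ref{theo:dos}, $m_0-m_0'$ has a smooth density on $(0,\infty)$. Under the assumption of Theorem~\ref{theo:bands}, $m_\gamma=m_\gamma'$ for all $\gamma\in\Gamma$.
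\end{prop}

\begin{prop}
\label{prop:trace}
Let $\gamma\in\Gamma$, $L>|\gamma|$ and $r\ge2$. Assume that every polygon with displacement $\gamma$ and length $L$ has at least $r$ vertices. If $\chi\in C_c^\infty(\R)$ is supported close enough to $L$ and $\chi(L)=1$, then as $s\to+\infty$,
\begin{equation}
\label{eq:trace}
\int\chi(t)e^{ist}\dd m_\gamma(t)=s^{-2r}e^{isL}\big(S_{\gamma,r}(L)+o(1)\big).
\end{equation}
\end{prop}

Consequently, if the hypothesis of Proposition~\ref{prop:trace} holds for both crystals, then
\begin{equation}
\label{eq:SS}
S_{\gamma,r}(L)=S'_{\gamma,r}(L).
\end{equation}
Here $\gamma=0$ in the setting of Theorem~\ref{theo:dos}, and $\gamma$ is arbitrary in that of Theorem~\ref{theo:bands}.

From now on, the superscript $\sharp$ refers to either of the two crystals, and $Y^\sharp=X^\sharp-X^\sharp$. This set is a finite union of cosets of $\Gamma^\sharp$. In the setting of Theorem~\ref{theo:dos}, let
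\[
\cG^\sharp=\{A\in\mathrm O(3): A\Gamma\cap\Gamma^\sharp\text{ has rank }3\}.
\]
In the setting of Theorem~\ref{theo:bands}, let $\cG^\sharp=\{\pm\mathrm{Id}\}$. For vectors $b_1,\dots,b_r$ spanning $\R^3$, we define
\begin{equation}
\label{eq:C}
C^\sharp(b_1,\dots,b_r)=\frac1{|\Omega^\sharp|}\sum_{A\in\cG^\sharp}\ \sum_{a\in X^\sharp/\Gamma^\sharp}Z^\sharp(a)\prod_{i=1}^rZ^\sharp(a+Ab_i).
\end{equation}
The sum is finite, because only finitely many orthogonal maps send a given basis into $Y^\sharp$.

\begin{prop}
\label{prop:correlations}
In both settings, $C(b_1,\dots,b_r)=C'(b_1,\dots,b_r)$ whenever $r\ge4$ and $b_1,b_2,b_3$ are linearly independent.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:invariance}}

Let $R=(H(k)-z)^{-1}=R_0\sum_{n\ge0}(-VR_0)^n$. Since $\partial_z\tr(VR_0)^n=n\tr R_0(VR_0)^n$, we have $\partial_zB=\tr(R-R_0+R_0VR_0)$. Differentiating again,
\begin{equation}
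\label{eq:B2}
\partial_z^2B(k,z)=\sum_j(\lambda_j(k)-z)^{-2}-\tr R_0^2+2\langle V\rangle\tr R_0^3 .
\end{equation}

Assume that $\nu=N-N'$ decays rapidly. This function is bounded and vanishes near $-\infty$. For large negative $z$, set
\[
\Psi(z)=\int_0^\infty e^{i\kappa t}\dd(m_0-m_0')(t)-\int\frac{\nu(\lambda)}{\lambda-z}\dd\lambda .
\]
For each crystal, we divide \eqref{eq:B2} by the volume of the cell and average over $k$. Subtracting the two identities gives
\[
\partial_z^2\Psi(z)=2\big(\langle V\rangle-\langle V'\rangle\big)\int\frac{\mathrm dN_0(\lambda)}{(\lambda-z)^3}=c\,\big(\langle V\rangle-\langle V'\rangle\big)|z|^{-3/2},\qquad c>0 .
\]
Thus $\Psi$ is a linear combination of $|z|^{1/2}$, $z$ and $1$. By \eqref{eq:HS}, $\Psi(z)\to0$ as $z\to-\infty$. Hence $\Psi=0$ and $\langle V\rangle=\langle V'\rangle$. Now $(\lambda-\kappa^2)^{-1}=\int_0^\infty e^{i\kappa t}\lambda^{-1/2}\sin(t\sqrt\lambda)\dd t$. By uniqueness of the Laplace transform, $m_0-m_0'$ has the density
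\[
t\mapsto\int\nu(\lambda)\frac{\sin(t\sqrt\lambda)}{\sqrt\lambda}\dd\lambda ,
\]
which is smooth.

If the bands agree, then $N=N'$, so $\langle V\rangle=\langle V'\rangle$. By \eqref{eq:B2}, $B(k,\cdot)-B'(k,\cdot)$ is affine. It tends to $0$ at $-\infty$, so it vanishes. Taking Fourier coefficients in \eqref{eq:B} gives $m_\gamma=m_\gamma'$. \qed

\subsection{Proof of Proposition~\ref{prop:trace}}

\paragraph{Step 1 (high orders).}
Let $\kappa=s+i\sigma$ with $|s|\ge1$. We split $V$ according to whether $\dist(x,X)$ exceeds $|s|^{-2/3}$ or not. The first part is bounded by $C|s|^{2/3}$, and $\|R_0\|\le(2\sigma|s|)^{-1}$. The second part has $L^2(\Omega)$-norm at most $C|s|^{-1/3}$, and \eqref{eq:HS} applies to it. Hence $\|VR_0\|\le C|s|^{-1/3}$, uniformly in $k$.

Since $|\tr(VR_0)^n|\le\|VR_0\|_{\mathrm{HS}}^2\|VR_0\|^{n-2}$, the Fourier transform of the finite measure $e^{-\sigma t}\sum_{n\ge6r+3}m_{\gamma,n}$ is $\cO((1+|s|)^{-2r-1/3})$. Multiplying the measure by $\chi(t)e^{\sigma t}$ preserves this bound. It remains to treat each of the orders $n\le6r+2$.

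\paragraph{Step 2 (localization).}
Fix $n$ and a configuration $x^0$ of length $L$. A \emph{cluster} is a maximal interval of indices on which $x_i^0$ is constant. Clusters are counted modulo $n$, and there are at least two of them because $L>|\gamma|$. A cluster is a \emph{bend} if its incoming direction $u_{\rm in}$ differs from its outgoing direction $u_{\rm out}$. There is at least one bend, again because $L>|\gamma|$.

Near $x^0$ we write $\ell=\ell_{\rm int}+\varphi$, where $\ell_{\rm int}$ collects the segments inside the clusters and $\varphi$ those between clusters. The segments between clusters have smooth and positive lengths. For a bend $c$, let $y_c$ be the displacement of its first point from its position in $x^0$, and let $z_i$, $i\in c$, be the positions of its points relative to the first one. Then $\ell_{\rm int}$ does not depend on $y_c$, and
\[
\nabla_{y_c}\varphi(x^0)=u_{\rm in}-u_{\rm out}\neq0 .
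\]

The set $\{\ell\le L+1\}$ is compact. If the support of $\chi$ is small enough, a smooth partition of unity therefore reduces \eqref{eq:m}, with $f(t)=\chi(t)e^{ist}$, to finitely many integrals $I(s)$. Each is supported in a small neighbourhood of a configuration $x^0$ as above, on which the gradients $\nabla_{y_c}\varphi$ stay away from zero. We will use the bound
\begin{equation}
\label{eq:chain}
\sup_{w,w'}\int_{|z|\le1}\frac{\mathrm dz}{|z-w|\,|z-w'|}<\infty .
\end{equation}
Applied to the points of a cluster one at a time, starting from its ends, it shows that the singular factors below are integrable.

\paragraph{Step 3 (a bend which is not a nucleus).}
Suppose that a bend $c$ of $x^0$ lies outside $X$. If the neighbourhood is small enough, the integrand is smooth in $y_c$, and its singular factors do not depend on $y_c$. Repeated integration by parts in $y_c$ gives $I(s)=\cO(s^{-\infty})$.

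\paragraph{Step 4 (all bends are nuclei).}
Suppose that $x^0$ has $p$ bends, located at points $a_c\in X$. Between two bends the direction is constant. The points $a_c$ thus form a polygon with displacement $\gamma$ and length $L$, so $r\le p\le n$.

We integrate first in the $p$ variables $y_c$, and denote the remaining $3(n-p)$ variables by $v$. Lemma~\ref{lem:oscillatory} applies to the inner integral, uniformly in $v$. Its smooth amplitude consists of the cut-off, of $\chi(\ell)$, and of the inverse lengths of the segments between clusters. The bound \eqref{eq:osc-bound}, multiplied by the remaining singular factors, is integrable in $v$ by \eqref{eq:chain}. By \eqref{eq:osc-limit} and dominated convergence,
\[
s^{2p}I(s)=\sum_{(i_c)}\int h_{(i_c)}(v)\,e^{is\ell(x^*(v))}\dd v+o(1),\qquad h_{(i_c)}\in L^1 .
\]
The sum runs over the choices of one index $i_c$ in each bend. The configuration $x^*(v)$ has $x_{i_c}=a_c$, and its other $n-p$ points are affine coordinates for $v$.

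If $p>r$, this gives $I(s)=o(s^{-2r})$.

If $p=r<n$, the gradient of $\ell$ with respect to a free point is nonzero unless that point lies on the segment joining its neighbours. This is a null set. The image of $h_{(i_c)}\dd v$ under $\ell\circ x^*$ is therefore absolutely continuous, and the Riemann--Lebesgue lemma gives $I(s)=o(s^{-2r})$.

If $p=r=n$, then $x^0$ is a polygon and there is no variable $v$. Formula \eqref{eq:osc-limit} gives
\[
\lim_{s\to\infty}s^{2r}e^{-isL}I(s)=\psi(x^0)\,\frac{(-1)^r}{r|\Omega|}\prod_{i=1}^r\frac{-4\pi Z(a_i)}{|u_i-u_{i-1}|^2}\cdot\frac1{4\pi|a_{i+1}-a_i|},
\]
where $\psi$ is the cut-off. For $n=r$, the neighbourhoods of Step 3 contain no polygon, and those of the present step contain only their centre. Summing over the partition of unity yields \eqref{eq:trace}. \qed

\subsection{Proof of Proposition~\ref{prop:correlations}}

Let $r\ge4$. Let $d_1,\dots,d_r$ be nonzero, pairwise non-parallel vectors, with $d_1,d_2,d_3$ linearly independent. For a unit vector $e$, we denote by $d^\perp$ the projection of $d$ on $e^\perp$, and we set
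\[
Q_{ij}(t)=|t_id_i^\perp-t_jd_j^\perp|^2,\qquad t\in\R^r .
\]
These quadratic polynomials extend to $t\in\C^r$. The first lemma will separate the different orderings of the sides of a polygon.

\begin{lem}
\label{lem:order}
There exist a unit vector $e$, parallel to none of the $d_i$, and a point $t^*\in\C^r$ such that, for $i\ne j$, $Q_{ij}(t^*)=0$ if and only if $|i-j|=1$.
\end{lem}

\begin{proof}
Identify the oriented plane $e^\perp$ with $\C$. Write $\alpha_i$ for $d_i^\perp$, and set $\theta_i=\alpha_i/\overline{\alpha_i}$, $\xi_i=t_i\alpha_i$ and $\eta_i=t_i\overline{\alpha_i}$. Then $Q_{ij}=(\xi_i-\xi_j)(\eta_i-\eta_j)$. Define $t^*$ by $t_1^*=1$, by $\xi_{l+1}=\xi_l$ for odd $l$, and by $\eta_{l+1}=\eta_l$ for even $l$. Then $Q_{l,l+1}(t^*)=0$ for all $l$.

Moreover, $\xi_{l+1}/\xi_l=\theta_{l+1}/\theta_l$ for even $l$, and $\eta_l/\eta_{l+1}=\theta_{l+1}/\theta_l$ for odd $l$. If $j\ge i+2$, each of $\xi_j/\xi_i$ and $\eta_i/\eta_j$ is thus a nonempty product of ratios $\theta_{l+1}/\theta_l$ over disjoint pairs $\{l,l+1\}$.

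Such a product is a real-analytic function of $e$ on the sphere with the points $\pm d_i/|d_i|$ removed. It is not constant: when $e$ runs along a small circle around $d_l/|d_l|$, the factor containing $\theta_l$ winds around the unit circle, while the other factors are almost constant. For generic $e$, none of these finitely many products equals $1$.
\end{proof}

We fix this vector $e$. Given positive integers $n_1,\dots,n_r$, we set
\[
d_0=\sum_{i=1}^rd_i,\qquad n_0=\sum_{i=1}^rn_i,\qquad c_i=\frac{d_i}{n_i}\quad(0\le i\le r).
\]
We call $(n_1,\dots,n_r)$ \emph{regular} if the points $c_0,\dots,c_r$ are distinct, the points $c_1^\perp,\dots,c_r^\perp$ are distinct, and $c_1,\dots,c_r$ do not lie in a plane. The tuples which are not regular lie in the zero set of a nonzero polynomial. For the last condition, note that the plane through $c_1,c_2,c_3$ misses the origin, so it contains $c_4$ for at most one value of $n_4$.

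Fix a regular tuple. For $G\in\Gamma$, we set
\[
D_i=n_iG+d_i=n_i(G+c_i)\quad(0\le i\le r),\qquad\text{so that}\quad D_0=D_1+\dots+D_r .
\]
The next lemma shows that these vectors are determined by their lengths, up to a common isometry.

\begin{lem}
\label{lem:rigid}
There exist a finite set $\mathcal A^\sharp\subset\mathrm O(3)$ and a nonzero polynomial $P$ with the following properties. For each $A\in\mathcal A^\sharp$, the group $A\Gamma\cap\Gamma^\sharp$ has rank $3$. If $G\in\Gamma$ is large enough, $P(G)\ne0$, and $E_1,\dots,E_r\in Y^\sharp$ satisfy
\[
|E_i|=|D_i|\quad(1\le i\le r),\qquad|E_1+\dots+E_r|=|D_0|,
\]
then there is a unique $A\in\mathcal A^\sharp$ such that $E_i=AD_i$ for all $i$.
\end{lem}

\begin{proof}
Let $g=G/|G|$ and $\omega=(E_1+\dots+E_r)/|D_0|$. Both are unit vectors, and
\[
\sum_{i=1}^r\big(|E_i|-E_i\cdot\omega\big)=\sum_{i=1}^r|D_i|-|D_0|\le\sum_{i=1}^r\big(|D_i|-D_i\cdot g\big)=\cO(|G|^{-1}).
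\]
The terms on the left are nonnegative. Hence $\big|E_i-|E_i|\omega\big|^2=2|E_i|(|E_i|-E_i\cdot\omega)=\cO(1)$, and $E_i/n_i=|G|\omega+\cO(1)$. The vectors $\varepsilon_i=E_i/n_i-E_1/n_1$ are therefore bounded independently of $G$. They lie in finitely many cosets of the lattice $(n_1n_i)^{-1}\Gamma^\sharp$, so the tuple $\varepsilon=(\varepsilon_i)$ takes finitely many values.

Set $x=G+c_1$, $y=E_1/n_1$ and $\delta_i=c_i-c_1$. The equalities $|E_i|=|D_i|$ become
\begin{equation}
\label{eq:system}
|y|^2=|x|^2,\qquad 2y\cdot\varepsilon_i+|\varepsilon_i|^2=2x\cdot\delta_i+|\delta_i|^2\quad(2\le i\le r).
\end{equation}
For a given $\varepsilon$, let $\Sigma$ be the set of $x\in\R^3$ for which \eqref{eq:system} has a solution $y\in\R^3$. If a nonzero polynomial vanishes on $\Sigma$, we exclude this value of $\varepsilon$ by a factor of $P$.

Otherwise, consider the affine space of pairs $(x,y)$ solving the linear equations in \eqref{eq:system}. Its projection on $x$ is onto. Its dimension is at most $3$, because the $\delta_i$ span $\R^3$ and so $y$ determines $x$. It is thus the graph of an affine map $y=Ax+w$. The identity $|Ax+w|^2=|x|^2$ holds on $\Sigma$, hence everywhere. So $A\in\mathrm O(3)$ and $w=0$. The linear equations then give $\varepsilon_i=A\delta_i$, and therefore $E_i=AD_i$. The map $A$ depends only on $\varepsilon$, and it is unique because the $D_i$ span $\R^3$.

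Finally, suppose that $A\Gamma\cap\Gamma^\sharp$ has rank at most $2$. Then the condition $A(n_1G+d_1)\in Y^\sharp$ confines $G\in\Gamma$ to finitely many planes, which we exclude by further factors of $P$.
\end{proof}

\paragraph{The case of the density of states.}
We write
\[
F^\sharp(d_1,\dots,d_r)=C^\sharp(d_1,d_1+d_2,\dots,d_1+\dots+d_r),
\]
and $d_\pi=(d_{\pi(1)},\dots,d_{\pi(r)})$ for a permutation $\pi$. The substitution $(a,A)\mapsto(a+Ad_0,-A)$ in \eqref{eq:C} shows that $F^\sharp$ is unchanged when the order of its arguments is reversed.

We enlarge $\mathcal A^\sharp$ by the finitely many $A\in\cG^\sharp$ which send all of $d_1,\dots,d_r$ into $Y^\sharp$. We then choose $M\ge1$ such that $MA\Gamma\subset\Gamma^\sharp$ for all $A\in\mathcal A^\sharp$, and we take the same $M$ and $P$ for both crystals. Let $K\subset\R$ be the field generated by the coordinates of the points of $X$, $X'$ and of the $d_i$. It is finitely generated, and it contains the squared length of every side of every polygon in either crystal.

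By Lemma~\ref{lem:squares}, there is a sequence of vectors $G\in M\Gamma$ with
\[
|G|\to\infty,\qquad G/|G|\to e,\qquad P(G)\neq0,
\]
such that $|D_0|^2,\dots,|D_r|^2$ lie in distinct classes of $K^\times/K^{\times2}$. Take a large $G$ in this sequence and set $L=|D_0|+\dots+|D_r|$.

Square roots of elements of $K$ in distinct square classes are linearly independent over $K$. Indeed, the Galois group of the extension that they generate acts on them by distinct characters. Consider a closed polygon of length $L$, and group its sides by the square class of their squared length. Since lengths are positive, no group sums to zero. The classes which occur are therefore exactly those of $|D_0|^2,\dots,|D_r|^2$, and the sides in the $i$-th class have total length $|D_i|$. The polygon thus has at least $r+1$ vertices, and \eqref{eq:SS} gives
\[
S_{0,r+1}(L)=S'_{0,r+1}(L).
\]

If the polygon has exactly $r+1$ vertices, its side lengths are the distinct numbers $|D_i|$. Exactly one of its $r+1$ cyclic relabellings ends with the side of length $|D_0|$. By Lemma~\ref{lem:rigid}, the sides are then
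\[
AD_{\pi(1)},\ \dots,\ AD_{\pi(r)},\ -AD_0
\]
for a unique permutation $\pi$ and a unique $A\in\mathcal A^\sharp$. The directions $v_i=D_i/|D_i|$ satisfy
\begin{equation}
\label{eq:angles}
|G|\,(v_i-v_j)\to c_i^\perp-c_j^\perp,\qquad|v_i+v_0|\to2 .
\end{equation}
Conversely, for large $G$, every path in $X^\sharp$ with such sides is therefore a polygon. Since $AD_i\equiv Ad_i$ modulo $\Gamma^\sharp$, formula \eqref{eq:S} becomes
\[
S^\sharp_{0,r+1}(L)\prod_{i=0}^r|D_i|=\sum_\pi\frac{F^\sharp(d_\pi)}{|v_{\pi(1)}+v_0|^2\,|v_{\pi(r)}+v_0|^2\,\prod_{i=1}^{r-1}|v_{\pi(i+1)}-v_{\pi(i)}|^2}.
\]
We subtract the two identities, divide by $|G|^{2(r-1)}$ and use \eqref{eq:angles}. With $t_i=1/n_i$, this gives
\begin{equation}
\label{eq:paths}
\sum_\pi\frac{F(d_\pi)-F'(d_\pi)}{\prod_{i=1}^{r-1}Q_{\pi(i)\pi(i+1)}(t)}=0 .
\end{equation}
The numerators do not depend on the $n_i$, and \eqref{eq:paths} holds for every regular tuple. It is therefore an identity between rational functions of $t\in\C^r$.

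We multiply \eqref{eq:paths} by $\prod_{i=1}^{r-1}Q_{i,i+1}(t)$, cancel the common factors in each term, and evaluate at the point $t^*$ of Lemma~\ref{lem:order}. No remaining denominator vanishes. A term survives only if all the pairs $\{i,i+1\}$ are adjacent in $\pi$, that is, if $\pi$ is the identity or the reversal. Hence $F(d_1,\dots,d_r)=F'(d_1,\dots,d_r)$.

It remains to allow arbitrary $d_4,\dots,d_r$. The basis $d_1,d_2,d_3$ already restricts $A$ in \eqref{eq:C} to a finite subset of $\cG^\sharp$. So $F$ and $F'$ are periodic in each of $d_4,\dots,d_r$ with respect to a sublattice of finite index of $\Gamma$. Adding vectors of this sublattice makes the $d_i$ nonzero and pairwise non-parallel. This proves the proposition in the setting of Theorem~\ref{theo:dos}.

\paragraph{The case of the band functions.}
Now $\Gamma=\Gamma'$. We assume that $d_0\in\Gamma$, and we set
\[
T^\sharp(d_1,\dots,d_r)=\frac1{|\Omega|}\sum_{a\in X^\sharp/\Gamma}\ \prod_{i=0}^{r-1}Z^\sharp(a+d_1+\dots+d_i).
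\]
This expression is invariant under cyclic permutations, and it depends only on the $d_i$ modulo $\Gamma$. The independence conditions imposed on the $d_i$ are thus no restriction.

We choose $G$ as before, with $\gamma=D_0\in\Gamma$ and $L=|D_1|+\dots+|D_r|>|\gamma|$. By the argument on square classes, every polygon with displacement $\gamma$ and length $L$ has at least $r$ vertices. By Lemma~\ref{lem:rigid}, those with $r$ vertices have sides $AD_{\pi(1)},\dots,AD_{\pi(r)}$, where $A\in\mathcal A^\sharp$ and $AD_0=D_0$. For $A\ne\mathrm{Id}$, the last condition confines $G$ to a plane. After including these planes in the zero set of $P$, only $A=\mathrm{Id}$ remains. Then \eqref{eq:SS} and \eqref{eq:angles} give
\[
\sum_\pi\frac{T(d_\pi)-T'(d_\pi)}{\prod_{i=1}^{r}Q_{\pi(i)\pi(i+1)}(t)}=0,\qquad\pi(r+1):=\pi(1).
\]
Again we multiply by $\prod_{i=1}^{r-1}Q_{i,i+1}(t)$ and evaluate at $t^*$. The surviving permutations are the cyclic shifts of the identity and of the reversal, each with the factor $1/Q_{1r}(t^*)$. Hence the quantity
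\[
T^\sharp(d_1,\dots,d_r)+T^\sharp(d_r,\dots,d_1)=\frac1{|\Omega|}\sum_\pm\sum_{a\in X^\sharp/\Gamma}Z^\sharp(a)\prod_{i=1}^{r-1}Z^\sharp(a\pm b_i),\qquad b_i=d_1+\dots+d_i,
\]
is the same for both crystals. Here $r\ge4$ and $b_1,\dots,b_{r-1}$ are arbitrary, which proves the proposition. \qed

\subsection{Reconstruction of the crystal}

The last step is a variant of the classical fact that the correlations of all orders determine a function \cite{AK}.

\begin{proof}[Proof of Theorems~\ref{theo:dos} and~\ref{theo:bands}]
After a translation, $0\in X$. Let $b_1,b_2,b_3$ be a basis of $\Gamma$, and set $w(f)=f(0)f(b_1)f(b_2)f(b_3)$ for a function $f$ on $\R^3$. Let $\mathcal F^\sharp$ be the list, with repetitions, of the functions
\[
f(x)=Z^\sharp(a+Ax),\qquad a\in X^\sharp/\Gamma^\sharp,\quad A\in\cG^\sharp,
\]
for which $w(f)\ne0$. Both lists are finite, and $Z$ belongs to $\mathcal F$. By Proposition~\ref{prop:correlations},
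\begin{equation}
\label{eq:moments}
\frac1{|\Omega|}\sum_{f\in\mathcal F}w(f)\,\Phi(f)=\frac1{|\Omega'|}\sum_{f\in\mathcal F'}w(f)\,\Phi(f)
\end{equation}
whenever $\Phi(f)$ is a polynomial without constant term in finitely many values of $f$.

For each function $g\neq Z$ in the two lists, choose a point $x_g$ with $g(x_g)\ne Z(x_g)$. Take
\[
\Phi(f)=f(0)\prod_{g\ne Z}\big(f(x_g)-g(x_g)\big).
\]
This polynomial vanishes at every function of the lists except $Z$, and $\Phi(Z)\neq0$. The left-hand side of \eqref{eq:moments} is then nonzero, so $Z$ belongs to $\mathcal F'$. In other words, $Z(x)=Z'(a+Ax)$ for some $a$ and some $A\in\cG'$. In the setting of Theorem~\ref{theo:bands}, $A=\pm\mathrm{Id}$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Oscillatory integrals with Coulomb singularities}

Let $U\subset\R^3$ be an open ball centred at $0$, of radius less than a quarter of the minimal distance between nuclei.

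\begin{lem}
\label{lem:oscillatory}
For $c=1,\dots,p$, let $a_c\in X$ and let $(z_i)_{i\in I_c}$ be a finite family of distinct points of $U$. Let $f\in C_c^\infty(U^p)$. Let $\varphi$ be real and smooth on $\overline U^p$, with $|\nabla_{y_c}\varphi|\ge\mu>0$ for all $c$. Set
\[
J(s)=\int_{U^p}e^{is\varphi(y)}f(y)\prod_{c=1}^p\prod_{i\in I_c}V(a_c+y_c+z_i)\dd y .
\]
Then for $s\ge1$,
\begin{equation}
\label{eq:osc-bound}
|J(s)|\le Cs^{-2p}\prod_{c=1}^p\ \sum_{i\in I_c}\ \prod_{j\in I_c\setminus\{i\}}|z_i-z_j|^{-1}.
\end{equation}
The constant does not depend on the $z_i$, and it depends on $f$ and $\varphi$ only through $\mu$ and bounds on finitely many derivatives. Moreover, for fixed data and $s\to+\infty$,
\begin{equation}
\label{eq:osc-limit}
s^{2p}J(s)=\sum_{(i_c)}e^{is\varphi(y^*)}f(y^*)\prod_{c=1}^p\bigg(\frac{-4\pi Z(a_c)}{|\nabla_{y_c}\varphi(y^*)|^2}\prod_{j\in I_c\setminus\{i_c\}}V(a_c+z_j-z_{i_c})\bigg)+o(1),
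\end{equation}
where the sum runs over $I_1\times\dots\times I_p$ and $y_c^*=-z_{i_c}$.
\end{lem}

\begin{proof}
Let $\zeta\ge0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $i\in I_c$ and $y\in U$, set
\[
\vartheta_i(y)=\prod_{j\in I_c}\zeta\Big(\frac{|y+z_i|}{|y+z_j|}\Big),\qquad
W_i(y)=\frac{\vartheta_i(y)}{\sum_{j\in I_c}\vartheta_j(y)}\prod_{j\in I_c}V(a_c+y+z_j).
\]
The denominator is at least $1$, and the quotient equals $1$ near $-z_i$. On the support of $\vartheta_i$ we have $|y+z_j|\ge\frac12|y+z_i|$, and hence $|y+z_j|\ge\frac13|z_i-z_j|$. By \eqref{eq:admissible},
\[
|\partial^\alpha W_i(y)|\le C_\alpha\Pi_i\,|y+z_i|^{-1-|\alpha|},\qquad\Pi_i=\prod_{j\in I_c\setminus\{i\}}|z_i-z_j|^{-1}.
\]
The integral $J$ is the sum over $(i_c)$ of the integrals with amplitude $f\prod_cW_{i_c}(y_c)$. We fix one of them.

Take $\beta\in C_c^\infty(\R^3\setminus\{0\})$ with $\sum_{m\in\Z}\beta(2^{-m}w)=1$ for $w\neq0$. Insert the factors $\beta(2^{-m_c}s(y_c-y_c^*))$, and call $J_m$, $m\in\Z^p$, the resulting integrals. For each $c$ with $m_c>0$, we integrate by parts three times with the operator $(is)^{-1}|\nabla_{y_c}\varphi|^{-2}\nabla_{y_c}\varphi\cdot\nabla_{y_c}$, which preserves $e^{is\varphi}$. On the support, $|y_c-y_c^*|$ is bounded and comparable to $2^{m_c}/s$, so each integration gains a factor $C2^{-m_c}$. Thus
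\[
|J_m|\le C\prod_{c=1}^p\Pi_{i_c}\,s^{-2}\,2^{2m_c}\min(1,2^{-3m_c}).
\]
Summation over $m$ gives \eqref{eq:osc-bound}.

For fixed $m$, we substitute $y=y^*+w/s$ and use the limit in \eqref{eq:admissible}. With $\xi_c=\nabla_{y_c}\varphi(y^*)$, the quantity $s^{2p}e^{-is\varphi(y^*)}J_m$ tends to
\[
f(y^*)\prod_{c=1}^p\bigg(-Z(a_c)\prod_{j\in I_c\setminus\{i_c\}}V(a_c+z_j-z_{i_c})\int\beta(2^{-m_c}w)\frac{e^{i\xi_c\cdot w}}{|w|}\dd w\bigg).
\]
The sum of the last integrals over $m_c$ is the Fourier transform of $|w|^{-1}$ at $\xi_c\neq0$, namely $4\pi/|\xi_c|^2$. Dominated convergence in $m$ gives \eqref{eq:osc-limit}.
\end{proof}

\subsection{Lengths in distinct square classes}

We use the embedding theorem of Cassels \cite{Cassels}: \emph{if $\widetilde K$ is a finitely generated extension of $\Q$ and $\mathcal C\subset\widetilde K^\times$ is finite, then for infinitely many primes $p$ there is an embedding of $\widetilde K$ in $\Q_p$ which maps every element of $\mathcal C$ to a $p$-adic unit.}

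\begin{lem}
\label{lem:squares}
Let $K\subset\R$ be a finitely generated field, $\Lambda\subset K^3$ a lattice of $\R^3$, and $c_0,\dots,c_r$ distinct points of $K^3$. Let $P$ be a nonzero polynomial on $\R^3$ and $e$ a unit vector. Then there is a sequence of vectors $G\in\Lambda$ with $|G|\to\infty$, $G/|G|\to e$ and $P(G)\ne0$, such that the numbers $|G+c_i|^2$ lie in distinct classes of $K^\times/K^{\times2}$.
\end{lem}

\begin{proof}
In the coordinates $t\in\Z^3$ given by a basis of $\Lambda$, we have $|G+c_i|^2=f_i(t)$ with $f_i\in K[t_1,t_2,t_3]$. The complex zero sets of the $f_i$ are irreducible quadratic cones with distinct vertices. For each $i$ we can therefore choose $\tau^i\in\C^3$ and an index $l_i$ such that
\[
f_i(\tau^i)=0,\qquad\partial_{l_i}f_i(\tau^i)\neq0,\qquad f_j(\tau^i)\ne0\quad(j\ne i).
\]
Let $\widetilde K$ be generated over $K$ by the coordinates of the $\tau^i$. Let $\mathcal C$ consist of the nonzero elements among these coordinates, the coefficients of the $f_j$, and the values displayed above. Cassels's theorem gives distinct primes $p_0,\dots,p_r$ and embeddings $\iota_i:\widetilde K\to\Q_{p_i}$ mapping $\mathcal C$ to units.

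Let $\mathbf e_l$ denote the $l$-th coordinate vector. By the Chinese remainder theorem, the conditions
\[
t\equiv\iota_i(\tau^i)+p_i\,\mathbf e_{l_i}\pmod{p_i^2},\qquad0\le i\le r,
\]
define a coset of a subgroup of finite index of $\Z^3$. For $t$ in this coset, Taylor's formula shows that $\iota_i(f_i(t))$ has valuation $1$, while $\iota_i(f_j(t))$ is a unit for $j\ne i$. Hence $f_i(t)/f_j(t)$ is not a square in $K$.

Finally, the intersection of this coset with any open cone contains arbitrarily large cubic grids, arbitrarily far from the origin. The polynomial $P$ cannot vanish on such a grid once its size exceeds the degree of $P$. Shrinking the cone to the direction $e$ gives the sequence.
\end{proof}

\end{document}
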